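\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\oB}{\mathsf{B}}
\newcommand{\oD}{\mathsf{D}}
\newcommand{\oJ}{\mathsf{J}}
\newcommand{\oT}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ed}{\mathrm{e}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\LoSt}{\mathrm{LoSt}}
\newcommand{\SOS}{\mathrm{SOS}}
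\newcommand{\Ram}{\mathrm{Ram}}

\title{Linear-degree lower bounds for detecting graph lifts and certifying properties of random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kunisky and Yu (2024) proved that the local statistics hierarchy, at degree $2$ in the hidden labels, cannot tell a random lift of a Ramanujan graph from a random $d$-regular graph. We prove that it still fails at degree $cn$, where $n$ is the number of vertices. This holds for every $d\ge3$ and every Ramanujan or bipartite Ramanujan base graph, and the order of the degree is optimal. The same construction determines the power of the sum-of-squares hierarchy on random regular graphs for every symmetric pairwise objective, such as maximum cut: from large constant degree up to small linear degree, its value is arbitrarily close to the supremum of the objective over Ramanujan processes on the $d$-regular tree. We also show that linear-degree sum-of-squares cannot refute colorability with $\frac12\sqrt d+O(\log d)$ colors, which matches the spectral bound up to the additive term.
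\end{abstract}

\section{Introduction}

Fix $d\ge3$ and a $d$-regular multigraph $H$ on $[k]$ with adjacency matrix $M$, where a loop contributes $1$ to the degree. We consider the task of deciding whether a $d$-regular graph on $n=km$ vertices is uniformly random or is a random lift of $H$. The null distribution $\QQ$ is the uniform law $\sG(n,d)$ on simple $d$-regular graphs or, when $H$ is bipartite, the uniform law on bipartite ones. We write w.h.p.\ for ``with probability tending to $1$ as $n\to\infty$.''

To form a \emph{random lift}, replace each vertex of $H$ by a fiber of $m$ vertices, each edge by a random perfect matching between two fibers, and each loop by a random perfect matching inside a fiber. Condition on simplicity and number the vertices at random. We write $\PP$ for the joint law of the resulting graph $G$ and the map $\sigma:[n]\to[k]$ recording its fibers.

The graph $H$ is \emph{Ramanujan} if all eigenvalues of $M$ but one copy of $d$ have absolute value at most $2\sqrt{d-1}$. It is \emph{bipartite Ramanujan} if it is bipartite and this holds after also removing one copy of $-d$. For other $H$, an outlying eigenvalue reveals the lift. Kunisky and Yu \cite{KY} conjectured that in these two cases no polynomial-time test succeeds once a small fraction of the edges is rewired. Their main theorem supports this with a lower bound at degree $2$ of the local statistics hierarchy. They asked for lower bounds at higher degrees, and for sum-of-squares lower bounds on $\sG(n,d)$ at every constant degree. Both questions were raised again recently in \cite{Yu}. We answer them up to degree linear in $n$.

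\subsection{Main Results: Hardness of Detection at Linear Degree}

Given finitely many variables with finite ranges, let $\sP_D$ be the span of the functions that depend on at most $D$ of them. A \emph{pseudoexpectation of degree $D$} is a linear map $\pE:\sP_D\to\mathbb R$ with $\pE1=1$ and $\pE f^2\ge0$ for $f\in\sP_{D/2}$. For the variables $\sigma(u)\in[k]$, this is the usual notion for polynomials in the indicators $x_{u,i}=\mathbf 1\{\sigma(u)=i\}$, with their algebraic constraints built in.

For a graph $\alpha$ with $\mathrm{cc}(\alpha)$ components and a labelling $\tau:S\to[k]$ of some $S\subseteq V(\alpha)$, let $p_{\alpha,\tau}(\sigma,G)$ count the injective homomorphisms $\phi:\alpha\to G$ with $\sigma\circ\phi=\tau$ on $S$.

\begin{definition}[Local statistics \cite{BMR,KY}]
On input $G$, the program $\LoSt(D_x,D_G)$ with tolerance $\delta$ asks for a pseudoexpectation of degree $D_x$ in $\sigma$ such that
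\[
 \big|\pE\, p_{\alpha,\tau}(\sigma,G)-\EE_\PP\, p_{\alpha,\tau}\big|\le\delta n^{\mathrm{cc}(\alpha)}
 \quad\text{whenever } |S|\le D_x,\ |E(\alpha)|\le D_G,
\]
with no error allowed if $\alpha$ is edgeless. In the bipartite case, $\alpha$ carries a bipartition that $\phi$ must respect up to exchanging the sides, and $\sigma$ must send different sides of $G$ to different sides of $H$.
\end{definition}

\noindent
The associated test reports a lift when the program is feasible. In \cite{KY} the expectation under $\PP$ is replaced by its leading term. For each fixed $\alpha$ this changes it by $o(n^{\mathrm{cc}(\alpha)})$, which the tolerance absorbs.

\begin{theorem}[Local statistics hardness]\label{thm:main}
Let $H$ be Ramanujan or bipartite Ramanujan. For every $D_G$ and $\delta>0$ there is $c>0$ such that $\LoSt(cn,D_G)$ with tolerance $\delta$ is w.h.p.\ feasible on $G\sim\QQ$.
\end{theorem}

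The test thus errs on the null distribution, whatever noise is applied to the lift. The hypothesis on $H$ is necessary, since otherwise $D_x=2$ suffices for detection \cite{KY}. The order of the degree is also optimal, since a pseudoexpectation of degree $2n$ is a true expectation. For example, \cite{KY} give a cubic Ramanujan $H$ with a cut containing $17/18$ of its edges. Random cubic graphs w.h.p.\ have no cut above $0.925$ \cite{COLMS}, so $\LoSt(2n,1)$ with small tolerance rejects them.

\subsection{Main Results: Applications}

The certification lower bounds of \cite{KY} assume their conjecture. Ours concern the sum-of-squares hierarchy and are unconditional.

\paragraph{Pairwise objectives}
Let $\Sigma$ be finite and let $\psi:\Sigma^2\to\mathbb R$ be symmetric. Define $\SOS_D(\psi,G)$ as the supremum of $\pE\frac1{|E(G)|}\sum_{uv\in E(G)}\psi(\sigma(u),\sigma(v))$ over pseudoexpectations of degree $D$.

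Let $\TT$ be the $d$-regular tree. Following \cite{BSV}, an automorphism-invariant random labelling $\sigma:V(\TT)\to\Sigma$ is a \emph{Ramanujan process} if
\[
 |\mathrm{Cov}(f_u,f_v)|\le\frac{2\sqrt{d-1}}{d}\,\mathrm{Var}(f_u)\qquad\text{for adjacent }u,v,
\]
whenever $f_u$ is a fixed function of the isomorphism class of a finite labelled ball rooted at $u$. Let $\Ram_d(\psi)$ be the supremum of $\EE\,\psi(\sigma(u),\sigma(v))$ over these processes.

\begin{theorem}[Value of the hierarchy]\label{thm:value}
For all $d\ge3$, $\psi$ and $\delta>0$ there are $D_0$ and $c>0$ such that, w.h.p.\ for $G\sim\sG(n,d)$,
\[
 |\SOS_D(\psi,G)-\Ram_d(\psi)|\le\delta\qquad\text{for all }D_0\le D\le cn.
\]
\end{theorem}

\paragraph{Maximum cut and independence number}
We measure cuts as a fraction of the edges and independent sets as a fraction of the vertices.

\begin{theorem}\label{thm:cut}
For each row of Table~\ref{tab}, with $d$ fixed, and each $\delta>0$, there is $c>0$ such that the degree-$cn$ relaxation on $G\sim\sG(n,d)$ w.h.p.\ has value at least the listed lower bound minus $\delta$.
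\end{theorem}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{llll}
\hline
Problem & $d$ & Lower bound & Certificate\\
\hline
Max cut & any & $\lfloor d/2+\sqrt{d-1}\rfloor/d$ & $(d/2+\sqrt{d-1})/d$\\
 & 3 & $17/18>0.944$ & $0.953$\\
 & 4 & $113/124>0.911$ & $0.916$\\
Independent set & any & $\lfloor2\sqrt{d-1}\rfloor/(d+\lfloor2\sqrt{d-1}\rfloor)$ & $2\sqrt{d-1}/(d+2\sqrt{d-1})$\\
 & 3 & $17/36>0.472$ & $0.476$\\
 & 4 & $74/163>0.453$ & $0.457$\\
\hline
\end{tabular}
\caption{Linear-degree lower bounds and polynomial-time certificates. The certificates for general $d$ are Hoffman's bounds, up to $o(1)$. Those for $d\in\{3,4\}$ are from \cite{NRT}. The lower bounds for $d\in\{3,4\}$ use Ramanujan graphs found in \cite{KY,NRT}.}\label{tab}
\end{table}

\paragraph{Chromatic number}
Hoffman's bound w.h.p.\ refutes colorability with $\frac12\sqrt d$ colors. Linear degree does little better.

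\begin{theorem}\label{thm:color}
There is an absolute constant $C_0$ such that for every $d\ge3$ and some $c=c(d)>0$, w.h.p.\ degree-$cn$ sum-of-squares cannot refute that $G\sim\sG(n,d)$ has a proper coloring with at most $\frac12\sqrt d+C_0\log d$ colors.
\end{theorem}

\noindent
Banks, Kleinberg and Moore \cite{BKM} conjectured that no constant degree refutes $k$-colorability below the Kesten--Stigum threshold, that is, for $k>1+\sqrt{d-1}$. Theorem~\ref{thm:color} proves this for all large $d$.

\subsection{Related Work}

\paragraph{Local statistics and lifts}
The hierarchy is due to Banks, Mohanty and Raghavendra \cite{BMR}, and the use of lifts for quiet planting to Bandeira et al.\ \cite{BBKMW}. The local statistics lower bounds in these papers and in \cite{KY} have $D_x=2$. Yu \cite{Yu} showed that symmetric polynomial threshold functions of degree $c\log n$ cannot strongly detect noisy lifts of Ramanujan graphs.

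\paragraph{Sum-of-squares on sparse graphs}
For constant $d$, Mohanty, Raghavendra and Xu \cite{MRX} proved a degree-$4$ lower bound for maximum cut. Kothari, Potechin and Xu \cite{KPX} showed that the degree-$D$ value for independent set on $G(n,d/n)$ is $\Omega(1/(\sqrt d\,D^4))$ for large $d$, and suggested that the dependence on $D$ should be removable. Theorem~\ref{thm:cut} removes it for regular graphs and gives the sharp leading constant. For coloring, \cite{BKM} treat degree $2$, and \cite{KM,PX} treat higher degrees on Erd\H{o}s--R\'enyi graphs.

\paragraph{Techniques}
Pseudoexpectations built from closures of small sets come from work on pairwise independent predicates \cite{BGMT,BCK,KMOW}. Section~\ref{sec:networks} adapts that construction, with a continuity argument in place of Gram--Schmidt orthogonalization. Long induced paths in sparse graphs were used for integrality gaps in \cite{ABLT}, and local enforcement of global constraints appears in \cite{KOS}. Encoding neighborhoods as edge states is standard in local weak convergence \cite{BC}. The averaging of projections in Section~\ref{sec:general} is the device of quasicentral approximate units \cite{Arv}.

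\subsection{Open Problems}

\begin{enumerate}
\item The conjecture of \cite{KY} for arbitrary polynomial-time algorithms remains open.
\item Can the term $C_0\log d$ in Theorem~\ref{thm:color} be removed? Our argument does not reach $3$-colorability for $d=7$, which is treated conditionally in \cite{KY}.
\item Is $\Ram_d(\psi)$ approached by finite Ramanujan graphs?
\item Our constants $c$ are extremely small. What is their true dependence on $\delta$?
\end{enumerate}

\section{Preliminaries}

\subsection{Notation}

Put $q=d-1$. Distances between laws are in total variation, and distances between edges are taken in the line graph. For directed edges, $\bar e$ is the reversal of $e$, and $e\to f$ means that $f\ne\bar e$ starts where $e$ ends. Every other edge of $\TT$ lies \emph{ahead of} or \emph{behind} a directed edge $e$, according to whether it is on the side of the head or the tail. We write $L_0^2$ for a space of mean-zero functions.

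A pseudoexpectation of degree $D$ induces a true probability law on any $D/2$ variables. If each of a family of new variables is a function of at most $b$ old ones, it induces a pseudoexpectation of degree $D/b$ in the new variables.

Let $\ed(U)$ count the edges inside a vertex set $U$, and $\ed(U,K)$ those between $U$ and $K$. Call $G$ \emph{$(\eta,a)$-sparse} if $\ed(U)\le(1+\eta)|U|$ whenever $|U|\le an$. For every $\eta>0$ there is $a>0$ such that $G\sim\QQ$ is w.h.p.\ $(\eta,a)$-sparse. Indeed, in the configuration model the expected number of violating $j$-sets is at most $(O_d(1)(j/n)^\eta)^j$. We also use the standard fact that under $\PP$ and $\QQ$, w.h.p.\ only $o(n)$ vertices lie within a fixed distance of a cycle of a fixed length (see \cite[Section 3.1]{KY}).

\subsection{Star Laws}

Let $\Omega$ be a finite set of \emph{states} with an involution $\omega\mapsto\bar\omega$. A \emph{configuration} on a $d$-regular graph assigns states $Y_e$ to the directed edges so that $Y_{\bar e}=\overline{Y_e}$. It thus has one variable per edge. The \emph{star} at a vertex is the tuple of states of the edges leaving it.

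\begin{definition}
A \emph{star law} is an exchangeable law $\nu$ on $\Omega^d$ whose marginal $\pi$ has full support and is invariant under the involution. On $L^2_0(\pi)$ define
\[
 Jf(\omega)=f(\bar\omega),\qquad Tf(\omega)=\EE_\nu[f(\omega_2)\mid\omega_1=\omega],\qquad B=JT.
\]
The \emph{rate} $\rho(\nu)$ is the spectral radius of $B$. We call $\nu$ \emph{nondegenerate} if a sum $\sum_if_i(\omega_i)$ with $f_i\in L_0^2(\pi)$ vanishes $\nu$-almost surely only when every $f_i$ is zero.
\end{definition}

A star law defines an invariant \emph{Markov configuration} on $\TT$. Each star has law $\nu$, and the two sides of an edge are independent given its state. For $e\to e'$ we have $\EE[f(Y_{e'})\mid Y_e]=Bf(Y_e)$. We bound rates by the following form of the Ihara--Bass formula.

\begin{lemma}\label{lem:IB}
On a Hilbert space, let $J$ be a self-adjoint involution, $E$ an orthogonal projection, and $T=(1+\beta)E-\beta I$ with $0<\beta<1$. If $\|EJE\|\le2\sqrt\beta/(1+\beta)$, then $JT$ has spectral radius at most $\sqrt\beta$.
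\end{lemma}
\begin{proof}
For complex $z$ with $|z|>\sqrt\beta$ we have $z-JT=(z+\beta J)(I-XE)$, where $X=(1+\beta)(zJ-\beta)/(z^2-\beta^2)$. This is invertible if $I-EXE$ is invertible on the range of $E$. There, $I-EXE$ is a nonzero multiple of $z+\beta/z-(1+\beta)EJE$, and $z+\beta/z\notin[-2\sqrt\beta,2\sqrt\beta]$.
\end{proof}

Let $M$ be any nonnegative integer matrix with row sums $d$ such that $p_iM_{ij}=p_jM_{ji}$ for a positive probability vector $p$. Its star law $\nu_M$ has states $(i,j)$ with $M_{ij}>0$, and the involution swaps the coordinates. To sample it, draw $i\sim p$ and list $M_{ij}$ copies of each $(i,j)$ in random order. If $E$ is conditional expectation given the first coordinate, then $T=(dE-I)/q$ and $EJE$ acts as $M/d$. Lemma~\ref{lem:IB} with $\beta=1/q$ gives
\begin{equation}\label{eq:M}
 \|M\|_{L^2_0(p)}\le2\sqrt q\quad\Longrightarrow\quad\rho(\nu_M)\le q^{-1/2}.
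\end{equation}

\subsection{Refinements}\label{sec:refine}

A star law $\nu'$ is an \emph{$\eps$-refinement} of $\nu$ if some map of states that commutes with the involutions sends $\nu'$ to within $\eps$ of $\nu$. Errors add when refinements are composed. We use two kinds.

\paragraph{Perturbation}
Let $0<\eps<1$, and let $\Delta$ be a symmetric kernel on $\Omega^2$ with mean zero in each variable and $|\Delta|\le\eps/d^2$. The corresponding \emph{$\eps$-perturbation} of $\nu$ is
\begin{equation}\label{eq:perturb}
 (1-\eps)\,\nu+\eps\Big(1+\eps^{-1}\sum_{i<j}\Delta(\omega_i,\omega_j)\Big)\pi^{\otimes d}.
\end{equation}
Both components of this mixture have marginal $\pi$. It is an $\eps$-refinement, and $T$ becomes $(1-\eps)T+\Delta$, where $\Delta$ acts as an integral operator on $L_0^2(\pi)$. When $\Delta=0$ we call it \emph{plain}. A plain perturbation is nondegenerate and has rate $(1-\eps)\rho(\nu)$.

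\paragraph{Enlargement}
Let $Y$ be an invariant random configuration on $\TT$. The \emph{$R$-state} of a directed edge $e$ is the restriction of $Y$ to the ball of edges within distance $R$ of $e$, up to isomorphisms preserving the directed root edge. The $R$-states of the edges leaving a vertex have a star law $\nu_R$, which is a $0$-refinement of $\nu_0$. If $Y$ is the Markov configuration of $\nu$, then $\nu_0=\nu$ and we call $\nu_R$ an \emph{enlargement} of $\nu$.

Fix a directed edge $o$. Let $\sV$ be the space of mean-zero $L^2$ functions of $Y$ that are invariant under the stabilizer of $o$. Each $f\in\sV$ has a well-defined translate $f^e$ to any directed edge $e$. Set
\begin{equation}\label{eq:ops}
 \oJ f=f^{\bar o},\qquad \oT f=\frac1q\sum_{\bar o\to e}f^e,\qquad \oB f=\oJ\oT f=\frac1q\sum_{o\to e}f^e.
\end{equation}
The operators $\oJ$ and $\oT$ are self-adjoint contractions. Let $\Pi_R$ be conditional expectation given the ball of radius $R$ about $o$, and let $\sV_R=\Pi_R\sV$. The operators $J,T,B$ of $\nu_R$ are then $\oJ,\Pi_R\oT,\Pi_R\oB$ acting on $\sV_R$.

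\section{Local Statistics Algorithm: Proof of Theorem~\ref{thm:main}}

The main step is to imitate any star law of rate at most $q^{-1/2}$.

\begin{theorem}\label{thm:core}
Let $\rho(\nu)\le q^{-1/2}$ and $\eps>0$. There are $c,g>0$ such that, in either null model, $G$ w.h.p.\ has a pseudoexpectation of degree $cn$ on configurations with two properties. The star at each vertex lying on no cycle of length at most $g$ has law within $\eps$ of $\nu$. The stars at any two vertices at distance more than $g$ are independent.
\end{theorem}

Section~\ref{sec:networks} constructs pseudoexpectations for models whose correlations vanish exactly along long paths. The next two subsections reach such a model by small changes to $\nu$. Section~\ref{sec:rate} lowers the rate below $q^{-2}$, and Section~\ref{sec:cancel} cancels the correlation that remains.

\subsection{Nilpotent Networks}\label{sec:networks}

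A \emph{network} on $G$ gives each edge a variable $W_e$ with a finite range and a law of full support. In this subsection $\EE$ refers to the product of these laws. It also gives each vertex $v$ a function $F_v\ge0$ of the variables at $v$, with $\EE[F_v\mid W_e]=1$ for all $e$. For distinct edges $e,e'$ at $v$, the \emph{transfer operator} sends a mean-zero function $f(W_{e'})$ to $\EE[F_vf(W_{e'})\mid W_e]$.

The network is \emph{$L$-nilpotent} if the product of the $L$ transfer operators vanishes along every sequence $e_0,v_1,e_1,\dots,v_L,e_L$ of distinct, consecutively incident edges and vertices. Replacing some of the $F_v$ by $1$ preserves this property.

\begin{proposition}\label{prop:psd}
Given $L$, put $\eta=1/(20L)$, $\Lambda=2/\eta$ and $g=2\Lambda$. Fix $a>0$, and let $G$ be $(\eta,a)$-sparse with $n$ large. Consider an $L$-nilpotent network with $F_v=1$ whenever $v$ lies on a cycle of length at most $g$. There is a pseudoexpectation of degree $2\lfloor an/(8\Lambda^2)\rfloor$ under which the variables at $v$ have density $F_v$, and those at $u$ and $v$ are independent if $\dist(u,v)>g$.
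\end{proposition}

Put $s=an/2$. Call a vertex set $K$ \emph{closed} if $|K|\le s$ and
\[
 \ed(U)+\ed(U,K)\le(1+2\eta)|U|\quad\text{for all $U$ disjoint from $K$ with }|U|\le s.
\]
Every set $S$ with $\Lambda|S|\le s$ lies in a closed set of size at most $\Lambda|S|$. To see this, maximize $\ed(K)-(1+2\eta)|K|$ over $K\supseteq S$ with $|K|\le2s$. The maximum is at least $-2|S|$, and by sparsity it is at most $-\eta|K|$. So $|K|\le\Lambda|S|$, and maximality shows that $K$ is closed.

Write $F_U=\prod_{v\in U}F_v$, and let $\EE_K$ be conditional expectation given the variables on the edges meeting $K$.

\begin{lemma}\label{lem:peel}
Let $K$ be closed, and let $U$ be disjoint from $K$ with $|U|\le s$. Then $\EE_KF_U=1$, and $\EE_K[fF_U]\in\sP_j$ for every $j$ and $f\in\sP_j$.
\end{lemma}
\begin{proof}
We induct on $|U|$, the empty case being clear. We may assume that $f$ depends on at most $j$ edges and that $U$ contains no vertex of a cycle of length at most $g$. For $v\in U$, let $\deg v$ count its neighbors in $U\cup K$.

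Suppose that some $v\in U$ has $\deg v\le1$. Integrate $fF_v$ over the edges from $v$ to the complement of $U\cup K$. If $f$ involves none of them, the result is $f$. Otherwise at least one variable of $f$ is lost and at most one is gained. In both cases induction applies to $U\setminus\{v\}$.

Suppose now that all degrees are at least $2$. Since $K$ is closed,
\[
 \sum_{v\in U}(\deg v-2)+\ed(U,K)\le4\eta|U|.
\]
So at least $(1-4\eta)|U|$ vertices have degree $2$. They induce paths and cycles, and any such cycle is longer than $g$. Each path sends two edges to $K$ or to vertices of degree at least $3$, so there are at most $6\eta|U|$ paths. As $(1-4\eta)/(6\eta)\ge2L$, there is a path of $2L$ vertices of degree $2$.

Two \emph{end edges} join this path to the rest of $U\cup K$. Call the other edges meeting it \emph{private}. If $f$ involves at least two private edges, integrate out all private edges. At most the two end edges are gained, and the path is removed from $U$. Otherwise, one half of the path has no private edge of its own on which $f$ depends. Integrating the product of the $F_v$ in that half over its private edges gives $1$, by nilpotency, so that half can be removed. Induction applies in both cases. When $f=1$, every step leaves $f$ unchanged, which proves the first claim.
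\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:psd}]
Put $D=\lfloor s/(4\Lambda^2)\rfloor$. For each edge choose an orthonormal basis of functions that contains $1$, and call products of basis functions \emph{monomials}. For a monomial $f$ involving at most $2D$ edges, set
\[
 \pE f=\EE[fF_K],
\]
where $K$ is any closed set meeting all those edges. Two choices $K,K'$ both give $\EE[fF_{K\cup K'}]$ by Lemma~\ref{lem:peel}. Extend linearly to $\sP_{2D}$. The empty set is closed, so $\pE1=1$.

We claim that the form $(f,h)\mapsto\pE[fh]$ on $\sP_D$ is nondegenerate when all $F_v$ are strictly positive. Let $f=\sum_\chi\hat f(\chi)\chi\in\sP_D$ be nonzero, and let $\chi_0$ be a monomial of $f$ involving the most edges. Choose a closed set $K$ of size at most $2\Lambda D$ that contains both endpoints of each edge of $\chi_0$. For each monomial $\chi$ of $f$, choose a closed set $K_\chi\supseteq K$ meeting all edges of $\chi$, and put
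\[
 h=\sum_\chi\hat f(\chi)\,\EE_K[\chi F_{K_\chi\setminus K}].
\]
Lemma~\ref{lem:peel} gives $h\in\sP_D$. Computing $\pE[\chi h]$ with the set $K_\chi$ gives $\pE[fh]=\EE[h^2F_K]$.

No $F_{K_\chi\setminus K}$ involves an edge of $\chi_0$. Hence $\EE[\chi_0\chi F_{K_\chi\setminus K}]$ vanishes unless $\chi$ agrees with $\chi_0$ on those edges, which by maximality forces $\chi=\chi_0$. In that case it equals $1$. Thus $\EE[\chi_0h]=\hat f(\chi_0)\ne0$. So $h\neq0$ and $\pE[fh]>0$, proving the claim.

Now replace each $F_v$ by $1-t+tF_v$. This multiplies the transfer operators by $t$, so the network stays $L$-nilpotent. The matrix of the form in the monomial basis is continuous in $t$, is the identity at $t=0$, and is nonsingular for $0\le t<1$. It is therefore positive semidefinite at $t=1$.

Finally, let $u=v$ or $\dist(u,v)>g$, and take a closed $K\supseteq\{u,v\}$ with $|K|\le g$. Discard the vertices other than $u,v$ that lie on cycles of length at most $g$. What remains induces a forest, in which $u$ and $v$ lie in different components if they are distinct. Integrating out the other vertices leaf by leaf gives the stated marginals.
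\end{proof}

\subsection{Improving the Rate}\label{sec:rate}

\begin{proposition}\label{prop:rate}
Let $\nu$ be nondegenerate with $\rho(\nu)\le\theta q^{-1/2}$, where $0<\theta<1$. For every $0<\eps<1$, some $\eps$-perturbation of an enlargement of $\nu$ has rate at most $\theta^{4/3}q^{-1/2}$.
\end{proposition}

Implicit constants in this subsection may depend on $\nu$ and $\theta$, but not on the radius $R$. Let $Y$ be the Markov configuration of $\nu$. Let $V_e$ be the space of mean-zero functions of $Y_e$, and let $\sX=\bigoplus_eV_e$ be the Hilbert direct sum over the undirected edges of $\TT$. A finitely supported $\xi\in\sX$ defines the \emph{linear function} $\xi(Y)=\sum_e\xi_e(Y_e)$. Its variance is $\langle\xi,C\xi\rangle$, where the block $C_{ef}:V_f\to V_e$ is conditional expectation. Thus $\|C_{ef}\|=\|B^{\dist(e,f)}\|$.

An operator $K$ on $\sX$ is \emph{invariant} if it commutes with the automorphisms of $\TT$. It has \emph{range $N$} if $K_{ef}=0$ for $\dist(e,f)>N$. For any array of blocks and any $a>0$, put
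\[
 \|K\|_a=\sum_{\ell\ge0}\theta^{-a\ell}q^{\ell/2}\sup_{\dist(e,f)=\ell}\|K_{ef}\|.
\]
If $\dist(e,f)=\ell$, then at most $2q^{(i+j-\ell+1)/2}$ edges lie at distance $i$ from $e$ and $j$ from $f$, and there are none unless $|i-j|\le\ell\le i+j$. It follows that
\begin{equation}\label{eq:algebra}
 \|KK'\|_a=O_a(\|K\|_a\|K'\|_a),\qquad\|K\|=O_a(\|K\|_a).
\end{equation}
The first bound comes from summing a geometric series in $\ell$. The second is Schur's test with weights $q^{-\dist(o,e)/2}$. So the arrays with $\|K\|_a<\infty$ form a Banach algebra $\mathcal A_a$ of bounded operators. For $a<b$, the truncation $K^{\le N}$ to range $N$ satisfies
\begin{equation}\label{eq:trunc}
 \|K-K^{\le N}\|_a\le\theta^{(b-a)N}\|K\|_b,\qquad\|K^{\le N}\|_b\le\theta^{-(b-a)N}\|K\|_a.
\end{equation}

We first approximate $C$ by a covariance that decays faster and whose inverse has finite range. Put $\rho_1=\theta^{3/2}q^{-1/2}$.

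\begin{lemma}\label{lem:approx}
The operator $C$ is bounded and has a bounded inverse. Along a sequence $R\to\infty$ there are invariant positive definite operators $C'$ such that $(C')^{-1}$ has range $R$,
\[
 \|C'-C\|=o(1/R),\qquad\text{and}\qquad\|C'_{ef}\|\le e^{O(R)}\rho_1^{\dist(e,f)}.
\]
\end{lemma}
\begin{proof}
For $0\le t\le1$ let $C_t$ have blocks $t^{\dist(e,f)}C_{ef}$. These operators are uniformly bounded in $\mathcal A_{0.9}$. Let $S_{v,t}$ be the restriction of $C_t$ to the edges at $v$. It equals $(1-t)I+tS_{v,1}$, which is positive definite by nondegeneracy. As for Gaussian fields on trees,
\[
 C_t^{-1}=Q_t:=\sum_vS_{v,t}^{-1}-I.
\]
Indeed, let $\xi\in V_f$, and let $e(v)$ be the edge at $v$ nearest to $f$. By the Markov property, $S_{v,t}^{-1}$ sends the restriction of $C_t\xi$ to the edges at $v$ to the single component $(C_t\xi)_{e(v)}$. The edge $f$ equals $e(v)$ for two vertices $v$, and every other edge does for one. Hence $Q_tC_t\xi=\xi$, and taking adjoints gives the other identity.

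The path $Q_t$ is continuous in $\mathcal A_{0.9}$, with $Q_0=I$. Choose $0=t_0<\dots<t_j=1$ so finely that $X_i=\frac12\log(Q_{t_{i-1}}^{-1}Q_{t_i})$ is defined by its power series in $\mathcal A_{0.9}$. Any real power series $Z$ in $Q_{t_{i-1}}^{-1}Q_{t_i}-I$ satisfies $Z^*Q_{t_{i-1}}=Q_{t_{i-1}}Z$. So $Q_{t_i}=(e^{X_i})^*Q_{t_{i-1}}e^{X_i}$, and
\[
 Q_1=(e^{X_1}\cdots e^{X_j})^*(e^{X_1}\cdots e^{X_j}).
\]
Define $Q''$ by replacing each $X_i$ here with $X_i^{\le N}$, and put $R=\lceil\theta^{-0.75N}\rceil$. By \eqref{eq:algebra} and \eqref{eq:trunc}, as $N\to\infty$,
\[
 \|Q''-Q_1\|_{0.1}=O(\theta^{0.8N})=o(1/R),\qquad
 \|(Q'')^{\pm1}\|_{1.6}\le\exp\big(O(\theta^{-0.7N})\big)=e^{o(R)}.
\]
Let $Q'=(Q'')^{\le R}$, which is invariant and self-adjoint. Then $\|Q'-Q''\|_{1.5}\le\theta^{0.1R}e^{o(R)}$, so a Neumann series gives $\|(Q')^{-1}\|_{1.5}\le e^{o(R)}$. Since $Q_1$ has range $1$, we also have $\|Q'-Q_1\|_{0.1}=o(1/R)$. Take $C'=(Q')^{-1}$.
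\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rate}]
Take $R$ and $C'$ from Lemma~\ref{lem:approx}, with $R$ large, and put $Q'=(C')^{-1}$. Let $\sX^o\subseteq\sX$ be the subspace fixed by the stabilizer of $o$. The formulas \eqref{eq:ops} also define $\oJ,\oT,\oB$ on $\sX^o$, where they commute with every invariant operator. Let $\sX_R\subseteq\sX^o$ consist of the vectors supported within distance $R$ of $o$, and let $\sL_R=\{\xi(Y):\xi\in\sX_R\}\subseteq\sV_R$. The stabilizer has $2R+1$ orbits on these edges, so $\dim\sL_R=O(R)$.

\paragraph{(1) Nonlinear functions}
By the Markov property, conditioning a linear function on a ball gives a linear function. So the self-adjoint operators $\oJ$ and $\Pi_R\oT$ preserve $\sL_R$, and hence also its orthogonal complement $\sL_R^\perp$ in $\sV_R$.

Along a path $e_0\to\dots\to e_\ell$, the balls about $e_0$ and $e_\ell$ are independent given the ball about $e_1$. By induction, $(\Pi_R\oB)^\ell=\Pi_R\oB^\ell$ on $\sV_R$. For $\ell=2R$, the edge $e_R$ separates the two balls, so this operator maps $\sV_R$ into $\sL_R$. Therefore
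\begin{equation}\label{eq:nonlinear}
 (\Pi_R\oB)^{2R}=0\quad\text{on }\sL_R^\perp.
\end{equation}

\paragraph{(2) Linear functions}
Let $P$ be the orthogonal projection of $\sX^o$ onto $\sX_R$. For $K\in\{C,C'\}$ define on $\sX_R$ the symmetric operator
\[
 T_K=(PKP)^{-1/2}\,PK\oT P\,(PKP)^{-1/2}.
\]
This is the compression of $\oT$ to $\sX_R$ for the inner product $\langle\cdot,K\cdot\rangle$, written in orthonormal coordinates. The change of coordinates does not affect $\oJ$, which commutes with $PKP$. In particular $T_C$ represents $\Pi_R\oT$ on $\sL_R$. Let $\Gamma$ be the self-adjoint operator on $\sV_R$ that is represented by $T_{C'}-T_C$ on $\sL_R$ and vanishes on $\sL_R^\perp$. Since $C$ is bounded above and below, $\|\Gamma\|=o(1/R)$. We claim that $\widehat B=\oJ(\Pi_R\oT+\Gamma)$ satisfies
\begin{equation}\label{eq:power}
 \|\widehat B^\ell\|\le e^{O(R)}\rho_1^\ell\qquad\text{for all }\ell\ge0.
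\end{equation}
On $\sL_R^\perp$ this follows from \eqref{eq:nonlinear}, as $\Pi_R\oB$ is a contraction. On $\sL_R$, the operator $\widehat B$ is isometrically equivalent to $P'\oB$ on $(\sX_R,\langle\cdot,C'\cdot\rangle)$, where $P'$ is the $C'$-orthogonal projection onto $\sX_R$.

Let $\sZ\subseteq\sX^o$ consist of the vectors supported ahead of $o$ at distance more than $R$, and let $\sW=\sX_R\oplus\sZ$. The spaces $\sW$, $\sZ$ and $Q'\sZ$ are preserved by $\oB$. The space $Q'\sZ$ is $C'$-orthogonal to $\sX_R$, and it lies in $\sW$ because $Q'$ has range $R$. The compression of $Q'$ to $\sZ$ is invertible, so $\sW=\sX_R+Q'\sZ$. It follows that $P'\oB=P'\oB P'$ on $\sW$, and hence $(P'\oB)^\ell=P'\oB^\ell$ on $\sX_R$.

For $\xi,\zeta\in\sX_R$, the number $\langle\xi,C'\oB^\ell\zeta\rangle$ is an average of terms $\langle\xi,C'\zeta^e\rangle$ with $\dist(o,e)=\ell$. The supports of $\xi$ and $\zeta^e$ have size $e^{O(R)}$ and are at distance at least $\ell-2R$. The decay of $C'$ now gives \eqref{eq:power}.

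\paragraph{(3) Bounding the kernel}
To use $\Gamma$ in \eqref{eq:perturb} we must make its kernel uniformly small. We first show that linear functions are subgaussian. Reveal $Y_o$, and then reveal the stars one at a time, moving away from $o$. Given $\xi$, put $\zeta_e=\sum_fC_{ef}\xi_f$, where the sum is over those $f$ whose path to $o$ contains $e$. Each increment of the Doob martingale of $\xi(Y)$ is bounded by $O(\sum\|\zeta_e\|)$, summed over the newly revealed edges. By \eqref{eq:algebra}, $\|\zeta\|=O(\|\xi\|)$. So Azuma's inequality shows that $\xi(Y)$ is subgaussian with variance proxy $O(\|\xi\|^2)$.

Let $w$ be the random vector listing an orthonormal basis of $\sL_R$. Since $C$ is bounded below, each unit linear combination of its entries is $\xi(Y)$ with $\|\xi\|=O(1)$. A union bound over a net of the sphere gives $\Pr(|w|^2>t)\le e^{O(R)-\Omega(t)}$. Choose $t=t(R)$ with $t/R\to\infty$ and $t\|\Gamma\|\to0$, and let $\tilde w$ be $w\mathbf 1\{|w|^2\le t\}$ minus its mean. Then $|\tilde w|\le2\sqrt t$ and $\EE|w-\tilde w|^2\le e^{-\Omega(t)}$.

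Viewing $\Gamma$ as a matrix in this basis, put $\Delta(\omega,\omega')=(1-\eps)\langle\tilde w(\omega),\Gamma\tilde w(\omega')\rangle$. We have $|\Delta|\le4t\|\Gamma\|=o(1)$, so $\Delta$ defines an $\eps$-perturbation of $\nu_R$. The operator $B$ of this perturbation is $(1-\eps)(\widehat B+A)$ with $\|A\|\le e^{-\Omega(t)}$. Consider the norm $\sup_\ell\rho_1^{-\ell}\|\widehat B^\ell f\|$ on $\sV_R$. In this norm $\widehat B$ has operator norm at most $\rho_1$, and by \eqref{eq:power} $A$ has operator norm at most $e^{O(R)-\Omega(t)}=o(1)$. The rate is therefore at most $\rho_1+o(1)$, which is below $\theta^{4/3}q^{-1/2}$ for large $R$.
\end{proof}

\subsection{Cancelling Long Paths}\label{sec:cancel}

\begin{proposition}\label{prop:cancel}
Let $\rho(\nu)<q^{-2}$ and $0<\eps<1$. There is $L$ such that every $d$-regular graph has an $L$-nilpotent network of the following form. Each variable $W_e$ includes a state $Y_e$ of a configuration. Each $F_v$ is the density of a mixture $(1-\eps)\mu_v^0+\eps\mu_v^1$ of two laws with the same one-edge marginals, and under $\mu^0_v$ the star of $Y$ has law $\nu$.
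\end{proposition}
\begin{proof}
Fix $\lambda<1/q$ with $\lambda^2>\rho(\nu)$, and let $R\ge3$ be large. Give the vertices ranks in $[N]$, where $N=d^{R+1}$, so that distinct vertices within distance $R$ have different ranks. An \emph{arch} is a path of positive length whose two endpoints have equal rank and whose other vertices have smaller rank. It is \emph{minimal} if no proper subpath is an arch. We need two observations.

First, every path on $2^N$ vertices contains an arch. Either rank $N$ occurs twice, or some subpath on $2^{N-1}$ vertices avoids it and we use induction. So minimal arches have length between $R$ and $2^N$.

Second, distinct minimal arches along a path share no edge. Otherwise each would have an endpoint in the interior of the other, and each of the two endpoint ranks would be smaller than the other.

\paragraph{(1) The network}
Call an edge of an arch \emph{inner} if it is neither first nor last. Let $W_e$ consist of $Y_e$ and of one variable $Z_{\gamma,e}$ for each minimal arch $\gamma$ having $e$ as an inner edge. These coordinates are independent with law $\pi$. Under $\mu^0_v$, the star of $Y$ has law $\nu$, we have $Z_{\gamma,e}=Z_{\gamma,e'}$ whenever $e,e'$ are inner edges of $\gamma$ at $v$, and there is no other dependence.

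For each minimal arch $\gamma$, fix an orientation $e_1\to\dots\to e_\ell$, and define on $L_0^2(\pi)$
\[
 K_1=\lambda^\ell I,\qquad K_2=-\lambda^{-\ell}(1-\eps)^2B^{\ell-1}.
\]
Their kernels have mean zero in each variable and are $O(\lambda^\ell)$. Assign the term $K_1(Y_{e_1},Z_{\gamma,e_2})$ to the vertex between $e_1$ and $e_2$. Assign $K_2(Z_{\gamma,e_{\ell-1}},Y_{e_\ell})$ to the vertex between $e_{\ell-1}$ and $e_\ell$. Let $\mu^1_v$ have density $1+\eps^{-1}\Delta_v$, where $\Delta_v$ is the sum of the terms assigned to $v$. Counting paths gives $|\Delta_v|=O(\sum_{\ell>R}(q\lambda)^\ell)$, so this is a probability density for large $R$.

\paragraph{(2) Nilpotency}
Put $L=3\cdot2^N$ and consider $e_0,v_1,\dots,v_L,e_L$. Decompose the mean-zero functions of each $W_e$ orthogonally by the set of coordinates involved. A component involving at least two coordinates is annihilated by the terms $\Delta_v$. The law $\mu_v^0$ sends it either to zero or to the component with the same coordinates. One of these coordinates belongs to an arch, so the component vanishes within $2^N$ steps.

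On the remaining components, expand the product of transfer operators as a sum over \emph{histories}, which select one coordinate on each edge. A maximal run of $Z_\gamma$ in a history either reaches an end of the path, and has fewer than $2^N$ edges, or is entered and left through the two terms belonging to $\gamma$. In the latter case the path traverses all of $\gamma$, and the run consists of its inner edges.

Choose a minimal arch $\gamma$, of length $\ell$, among the middle $2^N$ vertices. By the second observation, each history either selects $Y$ on all of $\gamma$, or selects $Z_\gamma$ on its inner edges and $Y$ on its first and last edges. Pair the histories that differ only in this choice. Across $\gamma$, the two members of a pair contribute
\[
 (1-\eps)^{\ell-1}B^{\ell-1}+(1-\eps)^{\ell-3}K_1K_2=0,
\]
or the adjoint of this if $\gamma$ is traversed backwards. Hence the product vanishes.
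\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
We may assume $\eps<1$. A plain $\eps/3$-perturbation has rate at most $\theta q^{-1/2}$ with $\theta=1-\eps/3$. Choose $j\ge1$ with $\theta^{(4/3)^j}<q^{-3/2}$. Perform $j$ rounds, each consisting of a plain perturbation followed by Proposition~\ref{prop:rate}, both with parameter $\eps/(6j)$. This gives a $2\eps/3$-refinement of $\nu$ with rate below $q^{-2}$. Apply Proposition~\ref{prop:cancel} with parameter $\eps/3$, set $F_v=1$ on short cycles, and apply Proposition~\ref{prop:psd}. Finally, map the states back to those of $\nu$.
\end{proof}

\subsection{Proof of Local Statistics Hardness}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We treat the non-bipartite case first.

\paragraph{(1) Balanced labels}
By \eqref{eq:M}, Theorem~\ref{thm:core} applies to $\nu_M$ with a small $\eps$, to be fixed below. Let $\sigma_0(v)$ be the first coordinate of the state of a fixed edge leaving $v$. Call $v$ \emph{correct} for a labelling if it has exactly $M_{ij}$ neighbors of each label $j$, where $i$ is its own label. If the stars at $v$ and at its neighbors lie in the support of $\nu_M$, then $v$ is correct for $\sigma_0$.

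Partition the vertices into groups whose sizes are multiples of $k$ between $b$ and $2b$. Obtain $\sigma$ from $\sigma_0$ by a fixed rule that changes as few labels as possible in each group to make all labels equally frequent there. Then $\sigma$ is always \emph{balanced}, meaning that each fiber has size $n/k$. Each $\sigma(v)$ depends on at most $2b$ variables, so we obtain a pseudoexpectation of linear degree in $\sigma$.

For all but $o(n)$ vertices, the law of $\sigma_0(v)$ is within $\eps$ of uniform. The count of each label in a group has variance at most $2bd^{g+1}$, by independence at distance more than $g$. So for a large constant $b$, the expected number of changed labels is at most $3\eps n$. The expected number of incorrect vertices for $\sigma$ is therefore $O_d(\eps n)$.

\paragraph{(2) Moment constraints}
First let $\alpha$ be fully labelled, with at most $D_G$ edges, no isolated vertices, and $r$ components. Choose a root in each component, and let $i_1,\dots,i_r$ be the labels of the roots. Write $p_{\alpha,\tau}=\sum N(u_1,\dots,u_r)$, where $N$ counts the embeddings that send the roots to $u_1,\dots,u_r$. Each $N$ is bounded and depends on boundedly many labels.

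Suppose that the balls of radius $D_G$ about the $u_j$ are disjoint trees containing only correct vertices. Each labelled ball is then determined up to isomorphism by the label of its center. So
\[
 N(u_1,\dots,u_r)=\prod_ja_j\mathbf 1\{\sigma(u_j)=i_j\},
\]
with constants $a_j$ that depend only on $H,\alpha,\tau$. By balance, the right side sums over all tuples to $\prod_j(a_jn/k)$. Each difference of the two sides can be estimated under a true local law, and hence
\[
 \pE\, p_{\alpha,\tau}=\prod_j(a_jn/k)+O_{H,D_G}(\eps n^r)+o(n^r).
\]
The same argument applies under $\PP$, where every vertex is correct. For small $\eps$, the two expectations therefore differ by at most $\delta k^{-2D_G}n^r$.

Now let $(\alpha,\tau)$ be general, and let $\alpha_0$ be obtained by deleting its $j$ isolated vertices. On balanced labellings, $p_{\alpha,\tau}=\sum_{\tau_0}w_{\tau_0}p_{\alpha_0,\tau_0}$. Here $\tau_0$ ranges over at most $k^{2D_G}$ full labellings of $\alpha_0$. The weight $w_{\tau_0}\le n^j$ counts placements of the isolated vertices and does not depend on $(\sigma,G)$. This gives every constraint, with no error when $\alpha$ is edgeless.

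\paragraph{(3) $H$ is bipartite}
For $i=1,2$, let $\nu^{(i)}$ be $\nu_M$ conditioned on the center lying in side $i$ of $H$, and let $\pi_i$ be its marginal. Lemma~\ref{lem:IB} shows that the operator $B$ of $\nu_M$ has spectral radius at most $q^{-1/2}$ on $L^2_0(\pi_1)\oplus L_0^2(\pi_2)$. The product $\nu^{(1)}\otimes\nu^{(2)}$ is a star law for the involution $(\omega,\omega')\mapsto(\bar\omega',\bar\omega)$. The square of its operator is the restriction of $B^2\otimes B^2$ to the mean-zero functions in $L^2(\pi_1)\otimes L^2(\pi_2)$. So its rate is at most $q^{-1/2}$.

Apply Theorem~\ref{thm:core} to this product, and keep coordinate $i$ on the edges leaving side $i$ of $G$. The result is a configuration, and all but $o(n)$ stars on side $i$ have law within $\eps$ of $\nu^{(i)}$. The labelling $\sigma_0$ always sends side $i$ of $G$ to side $i$ of $H$. We may assume the same under $\PP$, since the statistics are symmetric in the two sides of $G$. Steps (1) and (2) now apply, with each group taken inside one side and balanced over the $k/2$ labels of that side.
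\end{proof}

\section{Applications}

\subsection{General Theory}\label{sec:general}

\begin{proof}[Proof of Theorem~\ref{thm:value}]
Since $\SOS_D$ is nonincreasing in $D$, we need a lower bound at degree $cn$ and an upper bound at degree $D_0$.

\paragraph{(1) Lower bound}
Let $\sigma$ be a Ramanujan process, put $Y_{uv}=(\sigma(u),\sigma(v))$, and use the notation of Section~\ref{sec:refine}. We have $\oT=(dE-I)/q$, where $E$ projects onto the functions invariant under the stabilizer of the tail of $o$. The Ramanujan property says that $\|E\oJ E\|\le2\sqrt q/d$. By Lemma~\ref{lem:IB}, $\oB$ has spectral radius at most $q^{-1/2}$.

Define a star law on $R$-states as follows. Draw $a$ uniformly from $[R]$, draw a star from $\nu_a$, and extend its coordinates independently to $R$-states using their conditional laws. This is a $0$-refinement of $\nu_0$, and its operator $T$ is $T'=\frac1R\sum_{a=1}^R\Pi_a\oT\Pi_a$. Put $\oD=\frac1R\sum_{a=1}^R\Pi_a$. Since $\oT\sV_a\subseteq\sV_{a+1}$,
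\[
 \oT\oD-T'=\frac1R\sum_{a=1}^R(\Pi_{a+1}-\Pi_a)\oT(\Pi_a-\Pi_{a-1}).
\]
This has norm at most $1/R$, and so does its adjoint $\oD\oT-T'$. The contraction $\oD$ commutes with $\oJ$, so $(\oJ T')^j=\oB^j\oD^j+O_j(1/R)$ for each $j$. Hence the rate is at most $q^{-1/2}+o(1)$ as $R\to\infty$.

For large $R$, a plain $\eps$-perturbation brings the rate below $q^{-1/2}$, and Theorem~\ref{thm:core} applies. Map the states to $0$-states, and label each vertex of $G$ by the first coordinate of the state of a fixed edge leaving it. On all but $o(n)$ edges, the pair of endpoint labels then has law within $O(\eps)$ of that of $(\sigma(u),\sigma(v))$. It remains to take $\sigma$ nearly optimal and $\eps$ small.

\paragraph{(2) Upper bound}
By Friedman's theorem \cite{Fri}, the nontrivial eigenvalues of $G\sim\sG(n,d)$ are w.h.p.\ at most $2\sqrt q+o(1)$ in absolute value. So if the upper bound fails, there are graphs $G_j$ whose nontrivial eigenvalues are bounded in absolute value by $\lambda_j\to2\sqrt q$, with pseudoexpectations $\pE_j$ of degree $j$ and value above $\Ram_d(\psi)+\delta$.

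For a function $f$ of finitely many labels of $\TT$, put $\langle f\rangle=\EE_\phi f(\sigma\circ\phi)$, where $\phi:\TT\to G_j$ is a uniformly random covering map. This is a function of $\sigma$ of bounded degree. Take independent maps $\phi_1,\phi_2,\dots$. For large $j$, the local laws of $\pE_j$ define the joint law of any fixed finite set of labels of $\sigma\circ\phi_1,\sigma\circ\phi_2,\dots$. Along a subsequence these laws converge to those of an exchangeable sequence of labellings of $\TT$. By de Finetti's theorem, there is a random law $\mu$ on labellings such that
\[
 \pE_j\,P(\langle f_1\rangle,\dots,\langle f_r\rangle)\to\EE\,P(\mu f_1,\dots,\mu f_r)
\]
for all polynomials $P$. Translating $f$ by an automorphism does not change $\langle f\rangle$, so $\mu$ is almost surely invariant.

Let $f_u$ be as in the definition of a Ramanujan process. Each of the expressions
\[
 \frac{\lambda_j}{d}\big(\langle f_u^2\rangle-\langle f_u\rangle^2\big)\pm\big(\langle f_uf_v\rangle-\langle f_u\rangle^2\big)
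\]
is a positive semidefinite quadratic form in the values of $f$ at the vertices of $G_j$. It is thus a sum of squares of bounded degree. Multiply it by the square of a polynomial in $\langle f_u\rangle,\langle f_u^2\rangle,\langle f_uf_v\rangle$ and pass to the limit. By the Weierstrass theorem, $\frac{2\sqrt q}{d}\mathrm{Var}_\mu(f_u)\pm\mathrm{Cov}_\mu(f_u,f_v)\ge0$ almost surely. Applying this to a countable dense set of functions shows that $\mu$ is almost surely Ramanujan. The values of the $\pE_j$ therefore tend to a limit that is at most $\Ram_d(\psi)$, a contradiction.
\end{proof}

\subsection{Maximum Cut and Maximum Independent Set}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Let $M$ satisfy the hypothesis of \eqref{eq:M}. Apply Theorem~\ref{thm:core} to $\nu_M$ and read off vertex labels as above. On all but $o(n)$ edges, the endpoint labels are $(i,j)$ with probability $p_iM_{ij}/d+O(\eps)$. So any partition of the labels gives a cut of the corresponding value, up to $O(\eps)$.

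Similarly, let $S$ be a set of labels with $M_{ij}=0$ for $i,j\in S$. Select the vertices that have a label in $S$ and no neighbor with a label in $S$. This set is always independent, and its expected density is $p(S)-O(\eps)$.

For general $d$, use the matrices
\[
 \begin{pmatrix}d-b&b\\b&d-b\end{pmatrix}\ \text{with }b=\lfloor d/2+\sqrt q\rfloor,
 \qquad
 \begin{pmatrix}0&d\\b&d-b\end{pmatrix}\ \text{with }b=\lfloor2\sqrt q\rfloor.
\]
Their nontrivial eigenvalues are $d-2b$ and $-b$. The first gives a cut of value $b/d$, and the second has $p_1=b/(d+b)$. The value $17/18$ comes from the cubic Ramanujan graph of \cite{KY}, and the other three values from the Ramanujan graphs of \cite{NRT}.
\end{proof}

\subsection{Chromatic Number}

A perturbation creates a few vertices at which the coloring may fail. We arrange that these vertices induce a graph of maximum degree $2$, so that three new colors repair them.

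\begin{proof}[Proof of Theorem~\ref{thm:color}]
We may assume that $d$ is large, since $d+1$ colors always suffice.

\paragraph{(1) The initial law}
Let $3\le k\le\sqrt d$, and write $d=a(k-1)+r$ with $0\le r<k-1$. Define a star law on pairs of distinct colors as follows. Draw $i\in[k]$ uniformly. List $a$ copies of each $(i,j)$ with $j\ne i$, add one more copy for each $j$ in a random $r$-subset of $[k]\setminus\{i\}$, and shuffle.

Let $E$ be conditional expectation given $i$. By symmetry, $T=(1+\beta)E-\beta I$ for some $\beta$. If $Ef=0$ and $\|f\|=1$, then the sum of $f$ over a star has variance $d(1-q\beta)$. Only the random subset contributes to this sum, so the variance lies in $[0,r]$. Thus $1-d^{-1/2}\le q\beta\le1$. Also $\|EJE\|=1/(k-1)$. By Lemma~\ref{lem:IB}, the rate is at most $q^{-1/2}$ for some $k=\frac12\sqrt d+O(1)$.

\paragraph{(2) Guarded mixtures}
Put $\eps=1/(2d)$. Consider a mixture $(1-\eps)\mu^0+\eps\mu^1$ as in \eqref{eq:perturb} or Proposition~\ref{prop:cancel}. Its \emph{guarded} version adds two bits to each directed edge, a tail bit and a head bit, which reversal exchanges. A star is sampled as follows.
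\begin{itemize}
\item With probability $\eps$, draw the old states from $\mu^1$ and set all tail bits to $1$. Otherwise, draw them from $\mu^0$ and let the tail bits be independent $\mathrm{Bernoulli}(\frac1{2d-1})$ variables.
\item Independently, set the head bits to $1$ on a uniformly random set of $0$, $1$ or $2$ edges, with respective probabilities $\frac{d-1}{2d},\frac1d,\frac{d-1}{2d}$.
\end{itemize}
On a single edge the old state and the two bits are independent, and both bits have mean $1/d$. So the marginal is invariant under reversal. The head bits at a vertex are pairwise independent. Along a path, therefore, the vertices choose between $\mu^0$ and $\mu^1$ independently, and the bits on the two end edges involve only the first and last of these choices. Averaging over the other choices shows that a product of $\ell$ guarded transfer operators factors through a product of $\ell-2$ unguarded ones. Hence guarding does not increase the rate, and it turns an $L$-nilpotent network into an $(L+2)$-nilpotent one.

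A guarded plain perturbation is still nondegenerate. Suppose that $\sum_if_i$ vanishes on its support. When all tail bits are $1$, the old states are arbitrary and any single head bit can be switched on. So each $f_i$ is constant on the states with tail bit $1$. Every state with tail bit $0$ occurs in a star whose other tail bits are all $1$, so each $f_i$ is constant.

\paragraph{(3) Counting colors}
Say that a star law has \emph{type $t$} if the stars in its support can be sorted into $k+t$ classes with the following property. In any configuration, the vertices with stars in one of the first $k$ classes form an independent set, and those with stars in any one of the other classes induce maximum degree at most $2$. The initial law has type $0$, and enlargement preserves the type. A guarded perturbation raises the type by at most $1$. Indeed, the stars with all tail bits equal to $1$ form a new class, whose degree is bounded by the number of head bits equal to $1$. Every other star comes from $\mu^0$ and keeps its class.

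Run the proof of Theorem~\ref{thm:core} with every mixture guarded and every parameter equal to $1/(2d)$. Starting from $\theta=1-1/(2d)$, we need $O(\log d)$ rounds. We obtain a pseudoexpectation of linear degree in which each vertex off the short cycles lies, with probability $1$, in one of $k+O(\log d)$ classes as above.

Split each of the last $O(\log d)$ classes into three colors greedily, in the order given by a fixed proper $(d+1)$-coloring of $G$. The color of a vertex then depends on boundedly many variables. Define it arbitrarily on assignments where a relevant star lies outside its support. The $o(n)$ vertices on short cycles induce a $2$-degenerate graph, by sparsity, and receive a fixed coloring with three further colors.

Every edge $uv$ is now monochromatic with probability $0$. By Cauchy--Schwarz, $\pE[f\,x_{u,i}x_{v,i}]=0$ for every color $i$ and every $f$ of at most half the available degree. So the coloring constraints hold exactly at linear degree.
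\end{proof}

\end{document}
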